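\documentclass[peerreview]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs,cite}

\theoremstyle{remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sopt}{s^{\mathsf{opt}}}
\newcommand{\tr}{\mathsf{T}}

\begin{document}

\title{Column Sparsity of Johnson--Lindenstrauss Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Johnson--Lindenstrauss embedding maps $n$ points linearly into $\R^m$ and preserves their squared distances within a factor $1\pm\eps$. Its cost is governed by the number $s$ of nonzero entries per column. For $m=O(\eps^{-2}\log n)$, the known bounds on $s$ are $O(\eps^{-1}\log n)$, due to Kane and Nelson, and $\Omega(\eps^{-1}\log n/\log(1/\eps))$, due to Nelson and Nguyen. This work shows that neither bound is tight in general. Columns are treated as time-hopping signatures, and the Poisson law of their collisions is turned into an inequality valid for arbitrary sparse designs. It follows that $s=\Omega(\eps^{-1}\log n/\sqrt{\log(1/\eps)})$ for all $n\geq\eps^{-50}$. Polynomial hopping patterns attain this order when $n$ is polynomial in $1/\eps$. For general $m\leq n^{1/24}$, the optimal sparsity has the order of the geometric mean of the earlier upper and lower bounds as soon as $\eps^2m/\log n$ exceeds a constant times $(\log n/\log m)^2$. For smaller $m$ the new lower bound still holds, and its tightness remains open.
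\end{abstract}

\section{Introduction}

\IEEEPARstart{W}{hile} the number of rows needed by a Johnson--Lindenstrauss (JL) embedding is known to within a constant factor, the number of nonzero entries needed in each column is not: the best upper and lower bounds have been a logarithmic factor apart since 2013. This paper improves both bounds, and makes them meet over a wide range of parameters.

A JL embedding is an $m\times d$ matrix that preserves the squared distances among $n$ given points of $\R^d$ within a factor $1\pm\eps$. If each column has $s$ nonzero entries, applying the matrix costs $s$ operations per nonzero input entry. Such a matrix also describes a code-division system, where rows are chips, columns are signatures, and $s$ is the number of pulses per signature. Dense random signatures have nearly Gaussian cross-correlations. Sparse signatures interact only where their pulses collide, which gives heavier, Poisson tails. We will see that an embedding needs the former behavior while sparsity imposes the latter. The smallest feasible $s$ is the one at which the two become compatible.

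\subsection{Related Work}

The idea on which we build is due to Ferrante and Di Benedetto \cite{FerDiB}, who computed the spectral efficiency of random time-hopping (TH) CDMA. In their setting, two signatures with $s$ pulses on $m$ chips collide at rate $s^2/m$. For fixed $s$, the total interference seen by a user is then a Poisson mixture that no Gaussian law approximates, as its moments reveal; Gaussian behavior returns when $s$ is proportional to $m$. That work concerns independently drawn hops and does not consider dimensionality reduction.

The JL lemma \cite{JL} gives $m=O(\eps^{-2}\log n)$, which is optimal unless $\eps$ is very small \cite{LarNel,AloKla}. After the sparse constructions of Achlioptas \cite{Ach} and of Dasgupta, Kumar and Sarl\'os \cite{DKS}, Kane and Nelson \cite{KanNel} obtained $s=O(\eps^{-1}\log n)$ with this number of rows. Their block construction is precisely a random TH matrix. Cohen \cite{Coh} showed that $B$ times more rows reduce $s$ by a factor of order $\log B$. In the opposite direction, Nelson and Nguyen \cite{NelNgu} proved $s=\Omega(\eps^{-1}\log n/\log(m/\log n))$, which leaves a gap of order $\log(1/\eps)$ at the optimal number of rows. H{\o}gsgaard \textit{et al.} \cite{Hog} obtained $s=O(\eps^{-1}(\log n/\log(1/\eps)+\log^{2/3}n\,\log^{1/3}d))$, and extended the lower bound to small $d$. This closes the gap when $d$ is a sufficiently small power of $n$, with an exponent that vanishes with $\eps$, but gives no improvement when $d=n^{\Omega(1)}$. To our knowledge, \cite{KanNel,Coh,NelNgu} are still the best bounds for unrestricted $d$. Recent progress on sparse sketches \cite{Tro,Hei,HRT,Ber} concerns the embedding of subspaces, which is a different requirement.

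Several of our tools have precedents. Expanding a power of the inner product into squares underlies the Welch bounds \cite{Wel}. Normalized indicator vectors serve as test points in \cite{LarNel}, and Lemma~\ref{lem:peaky} below is a variant of the pigeonhole argument of \cite{NelNgu}. Sparse signatures obtained from polynomials are classical \cite{KauSin,Ein,DeV}. Combining a code with the Hanson--Wright inequality is the method of \cite{KanNel}, and large and small input entries are treated separately in \cite{DKS,Hog}.

\subsection{Main Contribution and Novelties}

The main result is that, with $B:=\eps^2m/\log n$, the quantity
\[
\frac{\log n}{\eps\sqrt{\log(m/\log n)\,\log B}}
\]
is a lower bound on the order of the sparsity whenever $B\geq2$ and $n\geq m^{24}$, and is its exact order if, in addition, $B\geq C(\log n/\log m)^2$ for an absolute constant $C$. The first ingredient is a Poisson lower bound on the cross-correlation tail of sparse signatures, which assumes neither a block structure, nor equal amplitudes, nor independent hops. The second is a point set that forces Gaussian cross-correlation tails on each of its embeddings. The third is a TH ensemble that is sparser than those of \cite{KanNel,Coh}, for any input dimension.

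In particular, at the optimal number of rows, the Nelson--Nguyen bound is not attained for any $n\geq\eps^{-50}$ as $\eps\to0$, and the Kane--Nelson sparsity is not optimal for $n$ polynomial in $1/\eps$. When $n$ is superpolynomial and $B$ is bounded, we do not determine the optimum; there, the gap is reduced from $\log(1/\eps)$ to $\sqrt{\log(1/\eps)}$.

\subsection{Paper Organization}

Section~\ref{sec:model} defines the problem and recalls the known bounds. Section~\ref{sec:main} presents the converse, the construction, and their comparison. Section~\ref{sec:conc} concludes, and the longer proofs are collected in the Appendices.

\subsection{Notations}

Vectors and matrices are set in bold type, $\bm e_i$ is the $i$th standard basis vector, and $[m]:=\{1,\dots,m\}$. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_{\mathsf F}$ for the Frobenius norm. The \emph{energy} of a set of entries is the sum of their squares. For an event $A$, $\E[Y;A]$ is the expectation of $Y$ times the indicator of $A$. Logarithms are natural, and $\F_q$ is the field with $q$ elements.

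\section{Reference Model}\label{sec:model}

\begin{definition}[\textit{Embedding and optimal sparsity}]
A matrix $\bm S\in\R^{m\times d}$ is an $\eps$-embedding of a finite set $X\subset\R^d$ if
\[
\big|\,\|\bm S(\bm x-\bm y)\|^2-\|\bm x-\bm y\|^2\big|\leq\eps\|\bm x-\bm y\|^2
\quad\text{for all }\bm x,\bm y\in X.
\]
The optimal sparsity $\sopt(n,m,\eps)$ is the least $s$ such that every set of at most $n$ points, in any dimension $d$, has an $\eps$-embedding with $m$ rows and at most $s$ nonzero entries per column. It is infinite if no such $s$ exists.
\end{definition}

The matrix may depend on $X$, and its entries are arbitrary reals. Since zero rows can be appended, $\sopt$ is nonincreasing in $m$. We assume $n\geq3$ and $m\geq2$, and put
\begin{equation}\label{eq:param}
B:=\frac{\eps^2m}{\log n},\qquad
\Lambda:=\log\frac{m}{\log n}=\log B+2\log\frac1\eps,\qquad
\rho:=\frac{\log n}{\log m}.
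\end{equation}
Thus $B$ measures the excess of rows over the optimal order, and $n=m^\rho$.

\begin{definition}[\textit{TH matrix}]
Let $m=sq$, and divide the rows into $s$ slots of $q$ chips. A TH matrix has, in each column and each slot, exactly one nonzero entry, equal to $\pm1/\sqrt s$.
\end{definition}

If the hops are independent and uniform, the number of chips shared by two columns is binomial with mean $s^2/m$, and close to Poisson for large $q$.

We will use the following result, which is the one-dimensional case of the subspace embedding theorem of \cite{Coh}. There is an absolute constant $C$ such that, for $\eps,\delta\in(0,1/2)$, $2<B'\leq1/\delta$ and any $d$, some random matrix with at most $CB'\eps^{-2}\log(1/\delta)$ rows and at most $C\eps^{-1}\log(1/\delta)/\log B'$ nonzero entries per column satisfies $\Prob(|\|\bm S\bm x\|^2-1|>\eps)\leq\delta$ for each unit vector $\bm x$. Taking $\delta=n^{-2}$, $B'=B/(2C)$ and a union bound over pairs gives, for $n\geq m$, $\eps<1/2$ and $B$ above an absolute constant,
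\begin{equation}\label{eq:cohen}
\sopt(n,m,\eps)=O\Big(\frac{\log n}{\eps\log B}\Big).
\end{equation}
The lower bound of \cite{NelNgu} has the same form, with $\Lambda$ in place of $\log B$.

\section{Sparsity of JL Embeddings}\label{sec:main}

We derive the converse in Section~\ref{sub:conv} and the construction in Section~\ref{sub:ach}. Section~\ref{sub:syn} puts them side by side.

\subsection{Converse}\label{sub:conv}

\subsubsection{Poisson tails of sparse signatures}

If the number of collisions is Poisson with mean $s^2/m$, the expected number of $j$-element sets of collisions is $(s^2/m)^j/j!$. Moreover, $j$ collisions with aligned signs produce a cross-correlation $j/s$. One might hope to avoid such cross-correlations by designing the supports, amplitudes and signs. The next theorem limits what any such design can do.

\begin{theorem}\label{thm:poisson}
Let $s$ and $j\leq m$ be positive integers, and let $\bm v,\bm v'$ be independent and identically distributed vectors in $\R^m$ taking finitely many values. Suppose that, surely, $\bm v$ has at most $s$ nonzero entries, $\|\bm v\|^2\geq3/4$, and every $j$ entries of $\bm v$ have energy at most $1/4$. Then $G:=\ip{\bm v}{\bm v'}$ and $t:=j/(11s)$ satisfy
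\begin{equation}\label{eq:poisson}
\E\big[(G/t)^{4j};\,|G|>t\big]\;\geq\;\frac1{j!}\Big(\frac{s^2}{m}\Big)^{j}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:poisson}.
\end{IEEEproof}

\begin{rem}
The restriction to $|G|>t$ is essential for our purpose. A bound on the full moment could be met by many small cross-correlations, whereas eq.~\eqref{eq:poisson} places the mass at level $j/s$ or above.
\end{rem}

\subsubsection{Gaussian tails of embeddings}

The point set of \cite{NelNgu} consists of the origin and the basis vectors, and it only forces cross-correlations to be $O(\eps)$. By adding polynomially many points, one controls their whole distribution.

\begin{lemma}\label{lem:test}
For every $d\geq100$ there is a set $X_d\subset\R^d$ of at most $d^3$ points with the following property. The columns $\bm v_1,\dots,\bm v_d$ of any $\eps$-embedding of $X_d$ satisfy
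\begin{equation}\label{eq:coh}
\big|\|\bm v_i\|^2-1\big|\leq\eps,\qquad |\ip{\bm v_i}{\bm v_{i'}}|\leq2\eps\quad(i\neq i'),
\end{equation}
and, for every $i$ and every $\tau>0$,
\begin{equation}\label{eq:gauss}
\big|\{i'\neq i:\ |\ip{\bm v_i}{\bm v_{i'}}|>\tau\}\big|\leq2d\exp\Big(-\frac{\tau^2\log d}{16\eps^2}\Big).
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:test}.
\end{IEEEproof}

The last hypothesis of Theorem~\ref{thm:poisson} can fail only for a few columns.

\begin{lemma}\label{lem:peaky}
Suppose that eq.~\eqref{eq:coh} holds with $\eps\leq1/100$, and let $1\leq j\leq m$. At most $7(5em/j)^j$ columns have $j$ entries of total energy greater than $1/4$.
\end{lemma}
\begin{IEEEproof}
For each set $T$ of $j$ rows, fix a $1/2$-net of the unit vectors supported on $T$, with at most $5^j$ points. If $\bm v_i$ has energy greater than $1/4$ on $T$, the net point $\bm w$ nearest to its normalized restriction satisfies $\ip{\bm w}{\bm v_i}\geq\frac78\cdot\frac12>0.4$. If $h\geq1$ columns satisfy this for the same $\bm w$, their sum has norm at least $0.4h$. By eq.~\eqref{eq:coh}, $0.16h^2\leq(1+\eps)h+2\eps h^2$, so $h\leq7$. There are at most $\binom mj5^j\leq(5em/j)^j$ net points in all.
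\end{IEEEproof}

\subsubsection{Lower bound on sparsity}

We apply Theorem~\ref{thm:poisson} to two columns drawn independently from an embedding of $X_d$. The two draws coincide with probability of order $1/d$, and this event is negligible in eq.~\eqref{eq:poisson} for $j$ up to the order of $\log n/\Lambda$. Comparing the Poisson and Gaussian tails at that value of $j$ gives the following.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that, if $0<\eps\leq1/250$, $B\geq2$ and $n\geq m^{24}$, then
\begin{equation}\label{eq:lower}
\sopt(n,m,\eps)\geq\frac{c\,\log n}{\eps\sqrt{\Lambda\log B}}.
\end{equation}
More precisely, let $d=\lfloor n^{1/3}\rfloor$. In every $\eps$-embedding of $X_d$ with $m$ rows, more than half of the columns have at least this many nonzero entries.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:lower}.
\end{IEEEproof}

\begin{rem}
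The second statement shows that eq.~\eqref{eq:lower} also bounds the average number of nonzero entries per column. The exponent $24$ has not been optimized.
\end{rem}

\subsection{Polynomial Hopping}\label{sub:ach}

The converse uses the Poisson law only up to about $\log n/\Lambda$ collisions. To match it, we look for signatures whose collision count stops there. Polynomials of degree of order $\rho$ have this property.

\begin{definition}[\textit{Polynomial TH ensemble}]\label{def:poly}
Let $q$ be prime, and let $r,s\geq1$ and $g\geq2$ be integers with $sg\leq q$. Fix disjoint sets $\Gamma_1,\dots,\Gamma_s\subset\F_q$ of size $g$. Draw the following, all independently and uniformly:
\begin{enumerate}
\item a polynomial $f_i$ over $\F_q$ of degree less than $4r$, for each $i\in[d]$;
\item a point $a_p\in\Gamma_p$, for each slot $p\in[s]$;
\item a sign $\sigma_{i,a}\in\{-1,1\}$, for each $i\in[d]$ and $a\in\F_q$.
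\end{enumerate}
The matrix $\bm S\in\R^{sq\times d}$ is the TH matrix whose $i$th column has, in slot $p$, the entry $\sigma_{i,a_p}/\sqrt s$ at chip $f_i(a_p)$.
\end{definition}

Two distinct polynomials agree at fewer than $4r$ points, and each of these points is selected with probability at most $1/g$. Both facts enter the next bound.

\begin{theorem}\label{thm:conc}
There is an absolute constant $C_0\geq1$ with the following property. Let $\bm S$ be as in Definition~\ref{def:poly}, with $q\geq256$ and $r\leq q^{1/8}/\log^2q$. Then, for every $d$ and every unit vector $\bm x\in\R^d$,
\begin{equation}\label{eq:conc}
\Prob\bigg(\big|\|\bm S\bm x\|^2-1\big|>\frac{C_0r}{s}\sqrt{\frac{\log q}{\log g}}\bigg)\leq8q^{-r}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:conc}.
\end{IEEEproof}

\begin{theorem}\label{thm:upper}
There are absolute constants $C_1,C_2$ such that, if $0<\eps<1$, $n\geq m$ and $C_1\rho^2\leq B\leq m^{1/10}$, then
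\begin{equation}\label{eq:upper}
\sopt(n,m,\eps)\leq\frac{C_2\log n}{\eps\sqrt{\Lambda\log B}}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:upper}.
\end{IEEEproof}

\begin{rem}
The ensemble does not depend on the points. Conversely, a random matrix that distorts each fixed vector with probability at most $n^{-2}$ has a realization that embeds $X_d$. Hence both bounds also apply to the distributional JL property, with failure probability $n^{-2}$ and input dimension at least $n^{1/3}$.
\end{rem}

\subsection{Synopsis of the Bounds}\label{sub:syn}

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that, if $0<\eps\leq1/250$, $n\geq m^{24}$ and $B\geq C\min\{\rho^2,1/\eps\}$, then
\[
\sopt(n,m,\eps)=\Theta\bigg(\frac{\log n}{\eps\sqrt{\log(m/\log n)\,\log(\eps^2m/\log n)}}\bigg),
\]
with absolute implied constants.
\end{corollary}
\begin{IEEEproof}
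The lower bound is Theorem~\ref{thm:lower}. If $B\geq1/\eps$ or $B>m^{1/10}$, then $\Lambda\leq10\log B$, and eq.~\eqref{eq:cohen} gives the upper bound. Otherwise $C\rho^2\leq B\leq m^{1/10}$, and Theorem~\ref{thm:upper} applies.
\end{IEEEproof}

\begin{corollary}\label{cor:opt}
Fix $B_0\geq2$, let $m=\lceil B_0\eps^{-2}\log n\rceil$, and let $\eps\to0$.
\begin{enumerate}
\item Uniformly over $n\geq\eps^{-50}$, $\sopt=\Omega\big(\eps^{-1}\log n/\sqrt{\log(1/\eps)}\big)$.
\item Fix $R\geq50$, and suppose $B_0\geq CR^2$. Uniformly over $\eps^{-50}\leq n\leq\eps^{-R}$, $\sopt=\Theta\big(\eps^{-1}\sqrt{\log n}\big)$.
\end{enumerate}
The implied constants depend only on $B_0$ and $R$.
\end{corollary}
\begin{IEEEproof}
Here $B_0\leq B\leq B_0+1$ and $\Lambda=\Theta(\log(1/\eps))$. For small $\eps$,
\[
m^{24}\leq(B_0+1)^{24}\,n^{48/50}\log^{24}n\leq n,
\]
so Theorem~\ref{thm:lower} gives the first claim. In the second, $\rho\leq R$ and $\Lambda=\Theta(\log n)$, so Corollary~\ref{cor:main} applies.
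\end{IEEEproof}

Table~\ref{tab:syn} compares these results with the earlier ones. By the second part of Corollary~\ref{cor:opt}, the exponent $1/2$ of $\log(1/\eps)$ in the first part cannot be lowered in any bound that holds for all fixed $B_0$ and all $n\geq\eps^{-50}$.

\begin{table}[t]
\centering
\caption{Order of the bounds on $\eps\,\sopt/\log n$.}
\label{tab:syn}
\begin{tabular}{lll}
\toprule
 & General $m$ & $m=\Theta(\eps^{-2}\log n)$\\
\midrule
Lower bound \cite{NelNgu} & $1/\Lambda$ & $1/\log(1/\eps)$\\
Upper bound \cite{KanNel,Coh} & $1/\log B$ & $1$\\
Lower bound, Theorem~\ref{thm:lower} & $1/\sqrt{\Lambda\log B}$ & $1/\sqrt{\log(1/\eps)}$\\
Upper bound, Corollary~\ref{cor:main} & $1/\sqrt{\Lambda\log B}$ if $B\geq C\rho^2$ & $1/\sqrt{\log(1/\eps)}$ if $n=\eps^{-O(1)}$\\\bottomrule
\end{tabular}
\end{table}

\section{Conclusions}\label{sec:conc}

The Poisson interference found in \cite{FerDiB} for random time hopping is, in the sense of Theorem~\ref{thm:poisson}, unavoidable for sparse signatures in general. Since a JL embedding must have Gaussian cross-correlation tails, this yields a lower bound on sparsity that exceeds the one of \cite{NelNgu} by a factor of order $\sqrt{\Lambda/\log B}$. Polynomial hopping improves the upper bound of \cite{KanNel,Coh} by the same factor when $B\geq C\rho^2$. In that range, which includes the optimal order of rows when $n$ is polynomial in $m$, the sparsity is now known to within a constant.

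Two cases are left open. One is $n<m^{24}$, where our converse does not apply. The other is $B<C\min\{\rho^2,1/\eps\}$, where eqs.~\eqref{eq:cohen} and \eqref{eq:lower} can still differ by a factor of order $\sqrt{\Lambda/\log B}$. The construction stops there because a polynomial pattern has at most $q$ slots, which requires $s^2\leq m$. Whether longer patterns can cut off the Poisson tail equally well is, at bottom, a question on the existence of codes.

\appendices

\section{Proof of Theorem~\ref{thm:poisson}}\label{app:poisson}

We introduce a weighted count $W$ of $j$-fold collisions, show that $G$ is large on average when weighted by $W$, and then remove the weight.

\medskip
\textit{Part 1: The collision count.}
Let $u_a:=v_a^2$ if $v_a^2\geq1/(4s)$, and $u_a:=0$ otherwise. For $T\subset[m]$ let $u_T:=\prod_{a\in T}u_a$. Define $u'_a$ and $u'_T$ from $\bm v'$ in the same way, and put
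\[
W:=\sum_{|T|=j}u_Tu'_T.
\]
The discarded entries of $\bm v$ have energy at most $1/4$, so $\sum_au_a\geq1/2$. After omitting any $j-1$ or fewer indices, the sum is still at least $1/4$. Choosing $j$ distinct indices one at a time therefore gives $j!\sum_{|T|=j}u_T\geq4^{-j}$. By independence and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:EW}
\E W=\sum_{|T|=j}(\E u_T)^2\geq\binom mj^{-1}\Big(\frac{4^{-j}}{j!}\Big)^2\geq\frac1{j!\,(16m)^j}.
\end{equation}
Every nonzero term of $W$ is at least $(4s)^{-2j}$. Hence
\begin{equation}\label{eq:EW2}
\E W\leq(4s)^{2j}\,\E W^2,
\end{equation}
and in particular $\E W^2>0$.

\medskip
\textit{Part 2: Positivity.}
For a multi-index $\alpha$, write $\bm v^\alpha:=\prod_av_a^{\alpha_a}$. The multinomial theorem and independence give
\[
\E[WG^{2j}]=\sum_{|T|=j}\ \sum_{|\alpha|=2j}\binom{2j}{\alpha}\big(\E[u_T\,\bm v^\alpha]\big)^2 .
\]
All terms are nonnegative. Keep only those $\alpha$ that equal $2$ on some set $T'$ of size $j$ and vanish elsewhere. Their coefficient is $c_j:=(2j)!/2^j$. Since $v_a^2\geq u_a\geq0$,
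\begin{equation}\label{eq:pos}
\E[WG^{2j}]\geq c_j\,\E\bigg[W\sum_{|T'|=j}\ \prod_{a\in T'}v_a^2\,(v_a')^2\bigg]\geq c_j\,\E W^2 .
\end{equation}

\medskip
\textit{Part 3: Truncation.}
From $4/11<1/e$ and $(2j)!\geq(2j/e)^{2j}$ we get
\begin{equation}\label{eq:tchoice}
(4st)^{2j}\leq(j/e)^{2j}\leq(2j)!/4^j\leq c_j/2 .
\end{equation}
Let $M:=\E[G^{4j};|G|>t]$. Split the left side of eq.~\eqref{eq:pos} according to whether $|G|\leq t$. Using the Cauchy--Schwarz inequality, and then eqs.~\eqref{eq:EW2} and \eqref{eq:tchoice},
\[
c_j\,\E W^2\leq t^{2j}\,\E W+\sqrt{M\,\E W^2}\leq\frac{c_j}2\,\E W^2+\sqrt{M\,\E W^2}.
\]
Thus $M\geq(c_j/2)^2\,\E W^2$. Applying eqs.~\eqref{eq:tchoice}, \eqref{eq:EW2} and \eqref{eq:EW} in turn,
\[
M\geq(4st)^{4j}(4s)^{-2j}\,\E W\geq t^{4j}\,\frac{(16s^2)^j}{j!\,(16m)^j},
\]
which is eq.~\eqref{eq:poisson}.\hfill$\square$

\section{Proof of Lemma~\ref{lem:test}}\label{app:test}

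Put $\ell:=\log d$.

\medskip
\textit{Part 1: The point set.}
For each integer $1\leq k\leq\ell$, we claim that there is a family $\mathcal F_k$ of at most $\lceil d^{11/5}\rceil$ subsets of $[d]$, each of size $k$, such that every $A\subset[d]$ with $|A|\geq d^{1-1/(2k)}$ contains a member of $\mathcal F_k$.

Such an $A$ has $|A|\geq\sqrt d\geq2k$. A uniformly random $k$-subset therefore lies in $A$ with probability at least
\[
\Big(\frac{|A|}{2d}\Big)^k\geq2^{-k}d^{-1/2}\geq d^{-6/5}.
\]
If $\lceil d^{11/5}\rceil$ subsets are drawn independently, the probability that none lies in $A$ is at most $e^{-d}$. There are at most $2^d$ sets $A$, so the claim follows.

Let $X_d$ consist of the origin, the vectors $\bm e_i$, and the vectors $\bm y_J:=k^{-1/2}\sum_{i\in J}\bm e_i$ for $J\in\mathcal F_k$ and $1\leq k\leq\ell$. Its size is at most $1+d+\ell\lceil d^{11/5}\rceil\leq d^3$.

\medskip
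\textit{Part 2: Cross-correlations.}
Let $\bm S$ be an $\eps$-embedding of $X_d$. Distances to the origin give the first part of eq.~\eqref{eq:coh}. If $\bm x,\bm y\in X_d$ are orthogonal unit vectors, then
\begin{equation}\label{eq:polar}
|\ip{\bm S\bm x}{\bm S\bm y}|=\tfrac12\big|\,\|\bm S\bm x\|^2+\|\bm S\bm y\|^2-\|\bm S(\bm x-\bm y)\|^2\big|\leq2\eps,
\end{equation}
which gives the second part.

Fix $i$ and $k\leq\ell$, and let $A_\pm:=\{i'\neq i:\pm\ip{\bm v_i}{\bm v_{i'}}>2\eps/\sqrt k\}$. If $A_+$ or $A_-$ contained some $J\in\mathcal F_k$, the pair $\bm e_i,\bm y_J$ would violate eq.~\eqref{eq:polar}. Hence
\begin{equation}\label{eq:Apm}
|A_+|+|A_-|\leq2d\,e^{-\ell/(2k)}.
\end{equation}

For $\tau\geq2\eps$, the set in eq.~\eqref{eq:gauss} is empty. For $\tau<2\eps$, take $k:=\lceil4\eps^2/\tau^2\rceil$, so that $2\eps/\sqrt k\leq\tau$ and $k\leq8\eps^2/\tau^2$. If $k\leq\ell$, eq.~\eqref{eq:gauss} follows from eq.~\eqref{eq:Apm}. If $k>\ell$, the right side of eq.~\eqref{eq:gauss} exceeds $2de^{-1/2}>d$, and there is nothing to prove.\hfill$\square$

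\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

\textit{Part 1: Parameters.}
The hypotheses give $\Lambda\geq11$ and $n\geq m^{24}\geq10^{120}$. Hence $d=\lfloor n^{1/3}\rfloor$ satisfies $d\geq28n^{1/4}$, and $\ell:=\log d\geq\frac14\log n$. Let
\[
j:=\Big\lfloor\frac{\log n}{24\Lambda}\Big\rfloor .
\]
Since $\Lambda\leq\log m\leq\frac1{24}\log n$, we have $j\geq1$, and so $j\geq\log n/(48\Lambda)$. Also $j\leq\log n\leq m$. Since $\Lambda\geq11$, we have $62m/j\leq2976\,\Lambda e^\Lambda\leq e^{2\Lambda}$, and therefore
\begin{equation}\label{eq:jchoice}
(62m/j)^{3j}\leq e^{6j\Lambda}\leq n^{1/4}\leq d/28 .
\end{equation}

Consider an $\eps$-embedding of $X_d$ in which at least $d/2$ columns have at most $s$ nonzero entries. We may assume that $s$ is an integer with $1\leq s\leq m$, and we must show that $s$ is at least the right side of eq.~\eqref{eq:lower}.

By Lemma~\ref{lem:peaky} and eq.~\eqref{eq:jchoice}, at most $d/4$ columns have $j$ entries of energy greater than $1/4$. Hence there is a set $I$ of at least $d/4$ columns that satisfy all the hypotheses of Theorem~\ref{thm:poisson}. Draw $i,i'$ independently and uniformly from $I$, and put $G:=\ip{\bm v_i}{\bm v_{i'}}$ and $t:=j/(11s)$. As $j!\leq j^j$, Theorem~\ref{thm:poisson} gives
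\begin{equation}\label{eq:P}
\E\big[(G/t)^{4j};|G|>t\big]\geq P:=\Big(\frac{s^2}{mj}\Big)^j .
\end{equation}

\medskip
\textit{Part 2: Equal indices.}
The event $i=i'$ has probability at most $4/d$, and on it $|G|\leq2$. Its contribution to the left side of eq.~\eqref{eq:P} is at most
\[
\frac4d\Big(\frac{22s}j\Big)^{4j}
=\frac{4P}d\Big(\frac{22^4s^2m}{j^3}\Big)^j
\leq\frac{4P}d\Big(\frac{62m}j\Big)^{3j}\leq\frac P2,
\]
where we used $s\leq m$, $22^4\leq62^3$ and eq.~\eqref{eq:jchoice}.

\medskip
\textit{Part 3: Distinct indices.}
Define
\begin{equation}\label{eq:z}
z:=\frac{\ell t^2}{16\eps^2j}=\frac{\ell j}{1936\,\eps^2s^2}.
\end{equation}
We claim that $z\leq60\log B$. This is clear if $z<16$, because $B\geq2$, so assume $z\geq16$.

By eq.~\eqref{eq:gauss} and $|I|\geq d/4$, for each integer $h\geq0$,
\[
\Prob(i\neq i',\ |G|>2^ht)\leq8\exp(-4^hjz).
\]
Split the event $|G|>t$ into the ranges $2^ht<|G|\leq2^{h+1}t$. Since $(h+1)\log16\leq4^hz/4$, the contribution of $i\neq i'$ to the left side of eq.~\eqref{eq:P} is at most
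\[
8\sum_{h\geq0}16^{j(h+1)}e^{-4^hjz}\leq8\sum_{h\geq0}e^{-3\cdot4^hjz/4}\leq16\,e^{-3jz/4}\leq e^{-jz/2}.
\]
Together with Part 2, this gives $P/2\leq e^{-jz/2}$, and hence $z\leq2\log(2mj/s^2)$. By eq.~\eqref{eq:z} and $\ell\geq\frac14\log n$,
\[
\frac{2mj}{s^2}=\frac{3872\,z\,\eps^2m}{\ell}\leq2^{14}Bz .
\]
As $2\log z\leq z/2$ for $z\geq16$, we obtain $z\leq4\log(2^{14}B)\leq60\log B$, as claimed.

Finally, eq.~\eqref{eq:z} yields
\[
s^2=\frac{\ell j}{1936\,\eps^2z}\geq\frac{\log^2n}{4\cdot48\cdot1936\cdot60\;\eps^2\Lambda\log B},
\]
which proves the theorem with $c=1/5000$.\hfill$\square$

\section{Proof of Theorem~\ref{thm:conc}}\label{app:conc}

Two standard inequalities are used. The first is the Chernoff bound: if $Y$ is a sum of independent variables with values in $[0,b]$, and $\E Y\leq\nu\leq y$, then
\begin{equation}\label{eq:chernoff}
\Prob(Y\geq y)\leq(e\nu/y)^{y/b}.
\end{equation}
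The second is the Hanson--Wright inequality \cite{RudVer}: for an absolute constant $C$, any symmetric $\bm A$ with zero diagonal, any $h>0$, and a vector $\bm\sigma$ of independent uniform signs,
\begin{equation}\label{eq:hw}
\Prob\big(|\bm\sigma^\tr\bm A\bm\sigma|>C(\sqrt h\,\|\bm A\|_{\mathsf F}+h\|\bm A\|)\big)\leq2e^{-h}.
\end{equation}

For $a,b\in\F_q$, call $\{i:f_i(a)=b\}$ a \emph{cell} at $a$. An ordered pair $i\neq i'$ \emph{collides} at $a$ if $f_i(a)=f_{i'}(a)$. Summing over the pairs that collide at $a$, define
\[
Z_a:=\sum\sigma_{i,a}\sigma_{i',a}\,x_ix_{i'},\qquad V_a:=\sum x_i^2x_{i'}^2 .
\]
Then
\begin{equation}\label{eq:err}
\|\bm S\bm x\|^2-1=\frac1s\sum_{p=1}^sZ_{a_p}.
\end{equation}
Let $\theta:=q^{-1/8}$, so that $r\theta\leq1/\log^2q$ by hypothesis. Call $i$ \emph{heavy} if $x_i^2>\theta$, and \emph{light} otherwise. The set $H$ of heavy indices has at most $q^{1/8}$ elements. Let
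\[
\kappa_a:=|H|-|\{f_i(a):i\in H\}|,
\]
and call $a$ \emph{crowded} if $\kappa_a\geq2$.

\medskip
\textit{Part 1: Typical polynomials.}
We show that each of the following fails with probability at most $q^{-r}$:
\begin{enumerate}
\item[(a)] the sum of $\kappa_a$ over the crowded points is at most $8r$;
\item[(b)] in every cell, the light entries of $\bm x$ have energy at most $4r\theta$;
\item[(c)] $\sum_{a\in\F_q}V_a\leq4r$.
\end{enumerate}

For (a), reveal the values $f_i(a)$, $i\in H$, one at a time. Then $\kappa_a$ counts the values that repeat an earlier one, and each does so with conditional probability at most $|H|/q$. Hence
\[
\Prob(\kappa_a\geq k)\leq\binom{|H|}k\Big(\frac{|H|}q\Big)^k\leq q^{-3k/4}.
\]
The values of a uniform polynomial of degree less than $4r$ at any $4r$ distinct points are independent. Hence so are the variables $\kappa_a$ at those points. If (a) fails, there are $h\leq4r$ distinct points at which $\kappa_a$ takes values $k_1,\dots,k_h\geq2$ with total $K\geq8r$. The points can be chosen in at most $q^h\leq q^{K/2}$ ways, and $q^{K/2-3K/4}\leq q^{-r}q^{-K/8}$. The failure probability is therefore at most
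\[
q^{-r}\sum_{h\geq1}\Big(\sum_{k\geq2}q^{-k/8}\Big)^h\leq q^{-r},
\]
since $q^{1/8}\geq2$.

For (b), the light energy in a given cell is a sum of independent variables in $[0,\theta]$, with mean at most $1/q$. By eq.~\eqref{eq:chernoff}, it exceeds $4r\theta$ with probability at most $(e/(4r\theta q))^{4r}\leq q^{-7r/2}$. There are $q^2$ cells, and $q^{2-7r/2}\leq q^{-r}$.

For (c), distinct polynomials agree at no more than $4r-1$ points, so
\[
\sum_aV_a\leq4r-1+q\sum_{i\neq i':\,f_i=f_{i'}}x_i^2x_{i'}^2 .
\]
The last term has mean at most $q^{1-4r}\leq q^{-r}$. By Markov's inequality, it exceeds $1$ with probability at most $q^{-r}$.

From now on, fix polynomials that satisfy (a)--(c). Write $Z_a=Z_a^{\mathsf H}+Z_a^{\mathsf L}$, where $Z_a^{\mathsf H}$ collects the pairs in which both indices are heavy. Let $V_a^{\mathsf L}$ be the part of $V_a$ that comes from the remaining pairs.

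\medskip
\textit{Part 2: Heavy pairs.}
A cell at $a$ contains at most $\kappa_a+1$ heavy indices. By $2|x_ix_{i'}|\leq x_i^2+x_{i'}^2$, this gives $|Z_a^{\mathsf H}|\leq\kappa_a$. The points $a_p$ are distinct, so by (a) the crowded ones contribute at most $8r$ to $|\sum_pZ_{a_p}^{\mathsf H}|$.

Let $Y_a:=Z_a^{\mathsf H}$ if $a$ is not crowded, and $Y_a:=0$ otherwise. At a point that is not crowded, at most one unordered heavy pair collides. Hence $Y_a$ equals $\pm\omega_a$ with equal probabilities, for a number $\omega_a$ with $\omega_a^2\leq2V_a$. By (c), $\sum_a\omega_a^2\leq8r$.

We need the following estimate, of the kind used in \cite{KeaSau}: for real $w$ and $g\geq2$,
\begin{equation}\label{eq:ks}
\log\Big(1+\frac{\cosh w-1}g\Big)\leq\frac{2w^2}{\log g}.
\end{equation}
If $|w|\geq\frac12\log g$, the left side is at most $\log\cosh w\leq|w|\leq2w^2/\log g$. Otherwise $\cosh w-1\leq w^2e^{|w|}/2\leq w^2\sqrt g/2$, and eq.~\eqref{eq:ks} follows from $\sqrt g\geq\log g$.

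The variables $Y_{a_p}$, $p\in[s]$, are independent. For real $\lambda$,
\[
\E e^{\lambda Y_{a_p}}=1+\sum_{a\in\Gamma_p}\frac{\cosh(\lambda\omega_a)-1}g
\leq\prod_{a\in\Gamma_p}\Big(1+\frac{\cosh(\lambda\omega_a)-1}g\Big).
\]
By eq.~\eqref{eq:ks}, $\E\exp(\lambda\sum_pY_{a_p})\leq\exp(16r\lambda^2/\log g)$. Optimizing over $\lambda$ gives
\[
\Prob\Big(\Big|\sum_pY_{a_p}\Big|>y\Big)\leq2\exp\Big(-\frac{y^2\log g}{64r}\Big).
\]
Thus, except with probability $2q^{-r}$,
\begin{equation}\label{eq:heavy}
\Big|\sum_pZ_{a_p}^{\mathsf H}\Big|\leq8r+8r\sqrt{\frac{\log q}{\log g}} .
\end{equation}

\medskip
\textit{Part 3: Pairs with a light index.}
By (b), $V_a^{\mathsf L}\leq8r\theta$ for every $a$. By (c), the sum $\sum_pV_{a_p}^{\mathsf L}$ of independent variables has mean at most $4r/g$. Apply eq.~\eqref{eq:chernoff} with $y=16r/\log g$. The base is $e\log g/(4g)\leq1/4$, and the exponent is $2/(\theta\log g)\geq r\log q$. Hence, except with probability $q^{-r}$,
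\begin{equation}\label{eq:frob}
\sum_pV_{a_p}^{\mathsf L}\leq\frac{16r}{\log g}.
\end{equation}

Fix points $a_p$ for which eq.~\eqref{eq:frob} holds. Then $\sum_pZ_{a_p}^{\mathsf L}=\bm\sigma^\tr\bm A\bm\sigma$, where $\bm\sigma$ lists the signs $\sigma_{i,a_p}$ and $\bm A$ is block diagonal, with one block for each cell at each $a_p$. The left side of eq.~\eqref{eq:frob} equals $\|\bm A\|_{\mathsf F}^2$.

If $\bm x_{\mathsf H}$ and $\bm x_{\mathsf L}$ are the heavy and light parts of $\bm x$ within a cell, the block of that cell is
\[
\big(\bm x_{\mathsf L}\bm x_{\mathsf L}^\tr-\bm D\big)+\big(\bm x_{\mathsf H}\bm x_{\mathsf L}^\tr+\bm x_{\mathsf L}\bm x_{\mathsf H}^\tr\big),
\]
where $\bm D$ is the diagonal of $\bm x_{\mathsf L}\bm x_{\mathsf L}^\tr$. The first term is a difference of positive semidefinite matrices of norm at most $\|\bm x_{\mathsf L}\|^2$. The second has norm $\|\bm x_{\mathsf H}\|\|\bm x_{\mathsf L}\|$, since the two vectors are orthogonal. Each block thus has norm at most $2\|\bm x_{\mathsf L}\|$, and by (b),
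\[
\|\bm A\|\leq4\sqrt{r\theta}\leq4/\log q .
\]
Eq.~\eqref{eq:hw} with $h=r\log q$ now shows that, except with probability $2q^{-r}$,
\begin{equation}\label{eq:light}
\Big|\sum_pZ_{a_p}^{\mathsf L}\Big|\leq4Cr\sqrt{\frac{\log q}{\log g}}+4Cr .
\end{equation}

The failure probabilities in the three parts add up to $8q^{-r}$. Since $g\leq q$, eqs.~\eqref{eq:err}, \eqref{eq:heavy} and \eqref{eq:light} prove the theorem with $C_0=16+8C$.\hfill$\square$

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Since $\rho\geq1$, we have $B\geq C_1$ and $m\geq C_1^{10}$. Both are as large as needed once $C_1$ is large. Also, $\rho\leq\sqrt B\leq m^{1/20}$. Choose
\[
r:=\lceil8\rho\rceil,\qquad g:=\lfloor B^{1/4}\rfloor,\qquad
s:=\bigg\lceil\frac{C_0r}\eps\sqrt{\frac{\log m}{\log g}}\bigg\rceil .
\]
Then $r\leq9\rho$, $2\leq g\leq m$ and $\log g\geq\frac18\log B$. With $C_2:=51C_0$, it follows that
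\begin{equation}\label{eq:sbound}
s\leq\frac{C_2\log n}{\eps\sqrt{\log m\,\log B}}.
\end{equation}
Since $\Lambda\leq\log m$, this is at most the right side of eq.~\eqref{eq:upper}.

Squaring eq.~\eqref{eq:sbound} gives $s^2\leq C_2^2\,m\rho/(B\log B)\leq C_2^2\,m/\sqrt B$. Hence $2gs^2\leq m$ if $C_1$ is large enough. By Bertrand's postulate there is a prime $q$ with $m/(2s)\leq q\leq m/s$. It satisfies $sq\leq m$ and $sg\leq q$, and also $\sqrt m\leq q\leq m$, because $s\leq\sqrt m/2$. For large $m$ we therefore have $q\geq256$ and
\[
r\leq9m^{1/20}\leq m^{1/16}/\log^2m\leq q^{1/8}/\log^2q .
\]

Theorem~\ref{thm:conc} thus applies. By the choice of $s$, the deviation in eq.~\eqref{eq:conc} is at most $\eps$, and the failure probability is at most $8m^{-4\rho}=8n^{-4}$. A union bound over the fewer than $n^2/2$ pairs of points shows that $\bm S$ is an $\eps$-embedding with probability at least $1-4n^{-2}>0$. Appending $m-sq$ zero rows completes the proof.\hfill$\square$

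\end{document}
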